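\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bm}{\mathbf{m}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator*{\Res}{Res}

\title{The intermediate long wave equation with large initial data:\\ inverse scattering, soliton resolution,\\ and the final state of dispersive shock waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
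\maketitle

\begin{abstract}
The Cauchy problem for the intermediate long wave equation, the finite-depth form of the Benjamin-Ono equation, is solved by inverse scattering for every real Schwartz initial condition. No smallness or genericity is assumed. The soliton resolution conjecture is then proved for these data: as $t\to+\infty$, the solution approaches a finite sum of solitons uniformly on the whole line, and the speeds and positions of the solitons are given explicitly by the scattering data. For the equation with small dispersion, this determines the soliton train into which a dispersive shock wave separates. In the zero-dispersion limit the train carries exactly the $L^2$ norm of the positive part of the initial condition.
\end{abstract}

\noindent\textbf{Key words.} Intermediate long wave equation, inverse scattering, soliton resolution, zero-dispersion limit.

\noindent\textbf{AMS subject classifications.} 35B40, 35Q51, 37K15, 37K40.

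\section{Introduction}

\subsection{Background: dispersive shock waves and solitons}
If weak dispersion is added to the inviscid Burgers equation $u_t+(u^2)_x=0$, a breaking wave turns into an expanding zone of rapid oscillations, the dispersive shock wave. In the computations of Zabusky and Kruskal~\cite{ZK}, the crests of these oscillations go on to separate as solitary waves. This picture contains two mathematical problems. The first is to describe the oscillations at a fixed time as the dispersion tends to zero. The second, the \emph{soliton resolution conjecture}, is to prove that every localized solution eventually splits into solitons and a decaying remainder.

For large data, progress on both problems has depended on an exact representation of the solution. For the Korteweg-de Vries equation this is the inverse scattering transform; see~\cite{LL,DVZ} for the first problem and~\cite{ES} for the second. For the Benjamin-Ono equation it is the explicit formula of G\'erard~\cite{Gerard}. Starting from that formula, Blackstone, Gassot, G\'erard, and Miller~\cite{BGGM} obtained the multi-phase profile of the dispersive shock wave for rational data, and Gassot, G\'erard, and Miller~\cite{GGM} proved soliton resolution. The survey~\cite{GGMsurvey} lists the few equations for which a formula of this type is known.

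\subsection{The intermediate long wave equation}
These two equations are the shallow and deep limits of one model of internal waves, the intermediate long wave (ILW) equation~\cite{Joseph,KKD}
\[
u_t+(u^2)_x=\partial_x\left(D\coth(\delta D)-\delta^{-1}\right)u,\qquad D:=-\ii\partial_x,
\]
in which $\delta>0$ is the depth. Replacing $u(t,x)$ by $2\delta\,u(4\delta^2t,2\delta x)$ reduces every depth to $\delta=\frac12$, so we study
\begin{equation}\label{eq:ILW}
u_t+(u^2)_x=\partial_x G(D)u,\qquad G(k):=k\coth(k/2)-2,\qquad u(0,x)=u_0(x).
\end{equation}
Its solitons~\cite{Joseph} are $Q_\kappa(x-c(\kappa)t)$ with $0<\kappa<\pi$, where
\begin{equation}\label{eq:soliton}
Q_\kappa(x):=\frac{2\kappa\sin\kappa}{\cosh(2\kappa x)+\cos\kappa},\qquad c(\kappa):=2-2\kappa\cot\kappa,\qquad \|Q_\kappa\|_{L^2}^2=2\kappa c(\kappa).
\end{equation}

We use the following facts about the Cauchy problem~\cite{ABFS,Saut}. For real $u_0\in H^\infty(\R)$ there is a unique global solution $u\in C^\infty(\R;H^\infty(\R))$. Its $L^2$ norm is conserved, and
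\begin{equation}\label{eq:H1}
\sup_{t\in\R}\|u(t)\|_{H^1}<\infty .
\end{equation}
If $u_0$ is in the Schwartz class $\mathcal S$, then $u\in C^\infty(\R;\mathcal S)$. This follows from weighted energy estimates by induction on the power of the weight, because $G$ is smooth with polynomially bounded derivatives.

The equation has multi-soliton solutions~\cite{CL}, and Kodama, Ablowitz, and Satsuma~\cite{KAS} developed a formal inverse scattering theory for it in 1982. The lack of a rigorous version is discussed in the survey of Saut~\cite{Saut}. Klipfel~\cite{Klipfel} studied the direct scattering map for small data. Harrop-Griffiths, Killip, and Vi\c{s}an~\cite{HKV} used a self-adjoint form of the Lax operator to obtain a priori bounds. On long-time behavior, Ifrim and Saut~\cite{IS} proved dispersive estimates for small data on long finite time intervals, and Mu\~noz, Ponce, and Saut~\cite{MPS} proved local decay results by virial identities. For small dispersion, Minzoni and Miloh~\cite{MM} computed the number of solitons formally, and Mitchell~\cite{Mitchell} analyzed multi-soliton ensembles that stand in for the true initial data. To our knowledge, neither an exact representation of the solution nor soliton resolution has been established for general large data. We prove both.

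\subsection{Main results: inverse scattering and soliton resolution}
The spectral problem of~\cite{KAS} can be written as
\begin{equation}\label{eq:spectral}
Df(x)+\mu\left(f(x+\ii)-f(x)\right)=u(x)f(x),\qquad x\in\R,
\end{equation}
for a function $f$ holomorphic and polynomially bounded in the strip $0<\Im x<1$. We parametrize positive values of $\mu$ by $k\in\R$ and set
\begin{equation}\label{eq:p}
\mu=p(k):=\frac{k}{1-\ee^{-k}},\qquad \mu^\sharp:=p(-k)=\mu-k,\qquad \Omega(k):=kG(k).
\end{equation}

The \emph{Jost functions} are the solution $M(x,\mu)$ tending to $1$ as $x\to+\infty$, for $\Im\mu\le0$, and the solution $N(x,\mu)$ tending to $1$ as $x\to-\infty$, for $\Im\mu\ge0$. Let
\begin{equation}\label{eq:a}
a(\mu):=1-\frac{\ii}{1-\mu}\int_\R u(x)M(x,\mu)\,\dd x,\qquad \tilde a(\mu):=\overline{a(\bar\mu)}.
\end{equation}
We will show that these objects exist for every real $u\in\mathcal S$. We will also show that $a$ has finitely many zeros, all simple and of the form
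\[
\mu_j=\kappa_j\cot\kappa_j-\ii\kappa_j,\qquad \pi>\kappa_1>\dots>\kappa_J>0,\qquad J\geq 0.
\]
The \emph{scattering data} consist of the $\kappa_j$ together with the norming constants $\gamma_j$ and the reflection coefficient $r(k)$, $k\neq0$, defined by
\begin{equation}\label{eq:data}
\frac1{\gamma_j}=\int_\R\ee^{-2\kappa_jx}|M(x,\mu_j)|^2\,\dd x,\qquad
\frac{N(x,p(k))}{\tilde a(p(k))}=1+r(k)\ee^{\ii kx}+o(1),\quad x\to+\infty .
\end{equation}
In the statements below these are the data of $u_0$, and $c_j:=c(\kappa_j)$.

\begin{problem}[Nonlocal Riemann-Hilbert problem]\label{prob:RH}
Given $(t,x)\in\R^2$, find a function $\bm(\mu)$ meromorphic in $\C\setminus[0,\infty)$ with the following properties.
\begin{enumerate}
\item Its restrictions to the two half-planes extend continuously to $\R\cup\{\infty\}$. The extensions agree at $0$ and equal $1$ at $\infty$.
\item For $\mu=p(k)$ with $k\ne0$,
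\begin{equation}\label{eq:jump}
\bm(\mu+\ii0)=\bm(\mu-\ii0)+r(k)\,\ee^{\ii(kx+\Omega(k)t)}\,\bm(\mu^\sharp-\ii0).
\end{equation}
\item Its only possible poles are simple poles at the $\bar\mu_j$, and
\begin{equation}\label{eq:residue}
\Res_{\mu=\bar\mu_j}\bm=\ii\bar\mu_j\gamma_j\,\ee^{-2\kappa_j(x-c_jt)}\,\bm(\mu_j).
\end{equation}
\end{enumerate}
\end{problem}

\begin{theorem}[Solution of ILW for large data]\label{thm:IST}
Let $u_0\in\mathcal S$ be real. Its scattering data are well defined, and Problem~\ref{prob:RH} has a solution for every $(t,x)$. Every solution satisfies
\[
\bm(0)=\exp\left(-\ii\int_x^{\infty}u(t,y)\,\dd y\right),
\]
where $u$ solves~\eqref{eq:ILW}. In particular $u(t,x)=-\ii\,\partial_x\log\bm(0)$.
\end{theorem}

Our main result is the following.

\begin{theorem}[Soliton resolution]\label{thm:SR}
Let $u_0\in\mathcal S$ be real, let $u$ solve~\eqref{eq:ILW}, and set
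\begin{equation}\label{eq:xj}
u^{\mathrm{sol}}(t,x):=\sum_{j=1}^JQ_{\kappa_j}(x-c_jt-X_j),\qquad
\ee^{2\kappa_jX_j}:=\frac{\gamma_j}{2\sin\kappa_j}\prod_{l<j}\left|\frac{\mu_j-\mu_l}{\mu_j-\bar\mu_l}\right|^2 .
\end{equation}
Then
\begin{equation}\label{eq:SR}
\lim_{t\to+\infty}\|u(t)-u^{\mathrm{sol}}(t)\|_{L^q(\R)}=0\quad\text{for }2<q\le\infty,
\end{equation}
and
\begin{equation}\label{eq:SR2}
\lim_{t\to+\infty}\|u(t)-u^{\mathrm{sol}}(t)\|^2_{L^2(\R)}=\|u_0\|_{L^2(\R)}^2-\sum_{j=1}^J2\kappa_jc_j .
\end{equation}
\end{theorem}

The symmetry $(t,x)\mapsto(-t,-x)$ gives the corresponding result as $t\to-\infty$.

We now return to dispersive shock waves. Let $u^\epsilon$ solve
\[
u_t+(u^2)_x=\partial_xG(\epsilon D)u,\qquad u(0,x)=u_0(x).
\]
Then $u^\epsilon(\epsilon t,\epsilon x)$ solves~\eqref{eq:ILW}. Theorem~\ref{thm:SR} provides parameters $\kappa_j^\epsilon$ and, in the original variables, a train $u^{\mathrm{sol},\epsilon}$ of solitons of widths $\epsilon/\kappa_j^\epsilon$. Define
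\begin{equation}\label{eq:h}
h(\xi):=\xi+\ee^{-\xi},\qquad \lambda(\kappa):=\kappa\cot\kappa+\log\frac{\sin\kappa}{\kappa}.
\end{equation}

\begin{corollary}[Final state of a dispersive shock wave]\label{cor:DSW}
For every real $u_0\in\mathcal S$ and $0<\kappa<\pi$,
\begin{equation}\label{eq:Weyl}
\lim_{\epsilon\to0}2\pi\epsilon\,\#\{j:\kappa_j^\epsilon>\kappa\}=\operatorname{area}\{(x,\xi)\in\R^2:h(\xi)-u_0(x)<\lambda(\kappa)\},
\end{equation}
and
\begin{equation}\label{eq:split}
\lim_{\epsilon\to0}\ \lim_{t\to+\infty}\|u^\epsilon(t)-u^{\mathrm{sol},\epsilon}(t)\|_{L^2(\R)}^2=\int_\R\min(u_0(x),0)^2\,\dd x .
\end{equation}
\end{corollary}

\begin{remark}[Scope]
We obtain no rate in~\eqref{eq:SR} and no asymptotic profile for the radiation. Corollary~\ref{cor:DSW} takes $t\to\infty$ before $\epsilon\to0$. The finite-depth analogue of the fixed-time asymptotics of~\cite{BGGM} is not proved here; Theorem~\ref{thm:IST} supplies an exact representation from which it can be approached.
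\end{remark}

\begin{remark}[Method]
Equation~\eqref{eq:spectral} is conjugate to the eigenvalue problem for the self-adjoint operator $L=h(D)-u$ of~\cite{HKV}. Both theorems come from conjugating $L$ by $\ee^{\theta x}$. For $\pi<\theta<2\pi$ the conjugated operator has imaginary part larger than $\pi$, however large $u$ is. This rules out singularities of the Jost functions. For $\theta=\pi$ it equals $\ii\pi$ plus a second self-adjoint operator. The two self-adjoint operators control the Jost functions on the two edges of a strip, and this gives a Hardy space bound that is uniform in $(t,x)$.

That bound lets us take weak limits in Problem~\ref{prob:RH}, so that one argument covers all regions of space. The scalar function $\Delta$ in Section~\ref{sec:long} is borrowed from the method of Deift and Zhou~\cite{DZ}. The principle that limits of translates are reflectionless is due, for Jacobi matrices, to Remling~\cite{Remling}, building on work of Breimesser and Pearson~\cite{BP}.
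\end{remark}

\subsection{Plan of the paper}
Section~\ref{sec:Jost} constructs the Jost functions. Section~\ref{sec:data} derives the properties of the scattering data and proves Theorem~\ref{thm:IST}. Section~\ref{sec:onepole} treats the case of one pole, to which the long-time analysis will reduce. The uniform bounds are proved in Section~\ref{sec:uniform}, Theorem~\ref{thm:SR} in Section~\ref{sec:long}, and Corollary~\ref{cor:DSW} in Section~\ref{sec:ZD}.

\section{The Jost functions for large potentials}\label{sec:Jost}

In this section $u\in\mathcal S$ is real and fixed. We write $\hat f(k)=\int\ee^{-\ii kx}f(x)\,\dd x$ and $\langle x\rangle=(1+x^2)^{1/2}$.

Let $S:=\{0<\Im\xi<\pi\}$. The substitution $\mu=\ee^{-\xi}$ identifies the closure of $S$ with $\{\Im\mu\le0\}\setminus\{0\}$, and we use $\mu$ and $\xi$ interchangeably as arguments. The left-hand side of~\eqref{eq:spectral} has symbol
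\[
\sigma_\mu(k):=k+\mu(\ee^{-k}-1)=h(\xi+k)-h(\xi).
\]
Its real zeros are $0$ and $k$ if $\mu=p(k)$, and only $0$ if $\mu\notin[0,\infty)$. If $f$ solves~\eqref{eq:spectral}, then $\psi=\ee^{\ii\xi x}f$ solves
\begin{equation}\label{eq:psi}
D\psi(x)+\psi(x+\ii)-u(x)\psi(x)=z\psi(x),\qquad z:=h(\xi).
\end{equation}
The operator $L:=h(D)-u$ is self-adjoint on the domain of $h(D)$ in $L^2(\R)$.

It is classical that $h$ maps $S$ conformally onto $\{\Im z<\pi\}\setminus[1,\infty)$. It maps the upper edge of $S$ bijectively onto the line $\Im z=\pi$, and it folds the real axis onto $[1,\infty)$. Moreover $h$ commutes with conjugation, and
\begin{equation}\label{eq:dissipative}
\Im h(\eta)\ge\Im\eta\qquad\text{if }\ \Im\eta\in[-\pi,0]\cup[\pi,2\pi].
\end{equation}
For $0\le\Im\xi\le\pi$ and $z=h(\xi)$, these facts locate the zeros of $h-z$:
\begin{itemize}
\item[(Z1)] There is none with $\Im\xi<\Im\eta\le3\pi/2$.
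\item[(Z2)] If $\Im z\ge-\pi$, those with $|\Im\eta|\le3\pi/2$ are $\xi$ and one further point $\xi^\sharp$, with $-\pi\le\Im\xi^\sharp\le0$. The two coincide only when $\xi=0$.
\item[(Z3)] If $\Im z<-\pi/2$, the only one with $-\pi/2\le\Im\eta\le3\pi/2$ is $\xi$.
\end{itemize}
For real $\xi$, the notation~\eqref{eq:p} corresponds to $k=\xi^\sharp-\xi$ and $\mu^\sharp=\ee^{-\xi^\sharp}$.

\subsection{Tempered solutions}
Consider any symbol $\sigma(k)=k+\mu\ee^{-k}-w$ with $\mu\neq0$ and $w\in\C$. This includes both $\sigma_\mu$ and $h-z$. In each horizontal strip $\sigma$ has finitely many zeros, of multiplicity at most two, and $|\sigma(k)|\gtrsim|k|+|\ee^{-k}|$ for large $|k|$. For small $\nu>0$ let
\[
g^\pm(x):=\frac1{2\pi}\int_{\R\pm\ii\nu}\frac{\ee^{\ii kx}}{\sigma(k)}\,\dd k ,
\]
the Fourier integrals being taken in the $L^2$ sense. Shifting contours shows that $g^\pm\in L^2+\langle x\rangle L^\infty$. We call $f$ a \emph{tempered solution} for $\sigma$ if $f\in\langle x\rangle^nL^2$ for some $n$ and $\sigma\hat f=\widehat{uf}$ in $\mathcal D'(\R)$.

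\begin{lemma}\label{lem:tempered}
Let $f$ be a tempered solution.
\begin{itemize}
\item[(a)] We have $uf\in\mathcal S$ and $f=[f]_\pm+g^\pm*(uf)$, where $[f]_\pm$ are exponential polynomials whose frequencies are real zeros of $\sigma$. The function $f$ extends holomorphically to $0<\Im x<1$ and smoothly to the closed strip. In that strip, $f-[f]_\pm$ and its derivatives decay rapidly as $\Re x\to\pm\infty$.
\item[(b)] Let $\alpha>0$. Suppose that $\sigma$ has no zeros in $0<\pm\Im k<\alpha$ and at most simple zeros on $\pm\Im k=\alpha$. If $[f]_\pm=0$, then $\ee^{\pm\alpha x}f$ is bounded on $\R$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The Fourier transform of $f-g^\pm*(uf)$ is annihilated by $\sigma$, so it is supported at the real zeros. Away from these zeros $\hat f=\widehat{uf}/\sigma$. Hence $f$ has one more derivative than $uf$ in polynomially weighted $L^2$ spaces, and $uf\in\mathcal S$ by induction.

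Now $\widehat{uf}/\sigma(k\pm\ii0)$ is a sum of two kinds of terms. The first is a function that remains in $\mathcal S$ after multiplication by $\ee^{-sk}$, $0\le s\le1$. The others are smooth cutoffs of $(k-k_0\pm\ii0)^{-j}$ at the real zeros $k_0$. Their inverse transforms are entire and decay rapidly as $\Re x\to\pm\infty$.

(b) Take the upper sign. A contour shift gives $\ee^{\alpha x}g^+\in L^2+L^\infty$ on $x>0$. Put $w_R(x)=\ee^{\alpha\min(x,R)}$. For $X\geq0$, the number $m_R=\sup_{x>X}w_R|f|$ is finite by (a). For $x>X$,
\begin{multline*}
w_R(x)|f(x)|\le\int_{y<X}\ee^{\alpha(x-y)}|g^+(x-y)|\,\ee^{\alpha y}|uf|(y)\,\dd y\\
+m_R\int_{y>X}\ee^{\alpha\max(x-y,0)}|g^+(x-y)||u(y)|\,\dd y .
\end{multline*}
The first integral is bounded in $x$. The second is at most $C\|\langle y\rangle u\|_{L^1\cap L^2(X,\infty)}$, which is below $\frac12$ for large $X$. Thus $m_R$ is bounded independently of $R$.
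\end{proof}

If $f$ is holomorphic, polynomially bounded, and continuous up to the boundary in $0<\Im x<1$, then $f(\cdot+\ii)$ has Fourier transform $\ee^{-k}\hat f$. So tempered solutions for $\sigma_\mu$ are the same as solutions of~\eqref{eq:spectral} in the sense of the introduction.

\subsection{Existence and dependence on the spectral parameter}

\begin{proposition}[Jost functions]\label{prop:Jost}
Let $\Im\mu\le0$ and $\mu\ne0$.
\begin{itemize}
\item[(i)] A tempered solution for $\sigma_\mu$ with $[f]_+=0$ vanishes. There is a unique tempered solution $M(\cdot,\mu)$ with $[M]_+=1$.
\item[(ii)] For each $x\in\R$, the function $M(x,\cdot)$ is holomorphic in $\Im\mu<0$. It extends continuously to the closed half-plane including $0$ and $\infty$, with
\[
M(x,\infty)=1,\qquad M(x,0)=\exp\Big(-\ii\int_x^\infty u\Big).
\]
\item[(iii)] The function $(1-\mu)a(\mu)$ is holomorphic in $\Im\mu<0$ and $C^1$ on $\{\Im\mu\le0\}\setminus\{0\}$. Moreover $a\to1$ as $\mu\to\infty$, and $a\to\exp(-\ii\int_\R u)$ as $\mu\to0$.
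\end{itemize}
\end{proposition}

\begin{proof}
Write $g^\pm_\mu$ for the kernels attached to $\sigma_\mu$.

\emph{Step 1: uniqueness.} Let $[f]_+=0$. By (Z1) and Lemma~\ref{lem:tempered}(b), $\ee^{(3\pi/2-\Im\xi)x}f$ is bounded. Take $\theta=5\pi/4$. Then $F:=\ee^{\theta x+\ii\xi x}f$ decays exponentially in both directions. Move the contour in $g_\mu^+$ to $\Im(\xi+k)=\theta$. The equation $f=g_\mu^+*(uf)$ becomes
\[
F=(h(D+\ii\theta)-z)^{-1}(uF).
\]
Since $u$ is real and $\Im z\le\pi$, inequality~\eqref{eq:dissipative} gives
\[
0=\Im\langle(h(D+\ii\theta)-z)F,F\rangle\ge\tfrac\pi4\|F\|_{L^2}^2 .
\]
Hence $f=0$.

\emph{Step 2: existence and regularity.} Define
\[
R_\theta(x):=\frac1{2\pi}\int_{\Im\eta=\theta}\frac{\ee^{\ii(\eta-\xi)x}}{h(\eta)-z}\,\dd\eta .
\]
By (Z1)--(Z3),
\begin{equation}\label{eq:green}
g_\mu^+(x)=R_{3\pi/2}(x)\quad(x>0),\qquad
g_\mu^+(x)=-\ii\sum_\eta\frac{\ee^{\ii(\eta-\xi)x}}{h'(\eta)}+R_\beta(x)\quad(x<0).
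\end{equation}
We use this in two overlapping cases. If $\Im z\ge-\pi$, then $\beta=-3\pi/2$ and $\eta$ runs over $\xi,\xi^\sharp$. If $\Im z\le-3\pi/4$, then $\beta=-\pi/2$ and $\eta=\xi$.

On each line used, $\ee^{-\eta}$ is purely imaginary, and its imaginary part has the sign of $\Im(\eta-z)$. Therefore
\begin{equation}\label{eq:lines}
|h(\eta)-z|^2\ge|\eta-z|^2+|\ee^{-\eta}|^2,\qquad|\Im(\eta-z)|\ge\pi/4 .
\end{equation}
By Plancherel's theorem, the terms $R_\theta$ in~\eqref{eq:green} belong to $\ee^{-\pi|x|/2}L^2$. They are $C^1$ functions of $\xi$ with values in $L^2$. The exponentials in the sum are bounded on $x<0$.

Near $\xi=0$, the map $\xi\mapsto\xi^\sharp$ is a holomorphic involution, and the sum equals
\[
\left(\frac1{h'(\xi)}+\frac1{h'(\xi^\sharp)}\right)+\ii\,\frac{\xi^\sharp-\xi}{h'(\xi^\sharp)}\int_0^x\ee^{\ii(\xi^\sharp-\xi)y}\,\dd y .
\]
Both coefficients are holomorphic at $0$. So the sum is $O(\langle x\rangle)$ and its $\xi$-derivative is $O(\langle x\rangle^2)$.

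It follows that $T_\mu f:=g_\mu^+*(uf)$ is a Hilbert-Schmidt operator on $\mathcal X:=\langle x\rangle^3L^2$. It is $C^1$ in $\xi$ on the closed strip and holomorphic inside. By Step 1 and the Fredholm alternative, $M=(I-T_\mu)^{-1}1$ exists and has the same regularity. The equation $M=1+T_\mu M$ transfers this regularity to each value $M(x,\mu)$.

\emph{Step 3: the limits $\mu\to0$ and $\mu\to\infty$.} In both limits $|z|\to\infty$. We claim that on each line used in~\eqref{eq:green},
\[
\frac1{h(\eta)-z}-\frac{\mathbf 1_{\Re z>0}}{\eta-z}\longrightarrow0\quad\text{in }L^2 .
\]
Indeed, this expression tends to zero pointwise. By~\eqref{eq:lines} it is $O(1/\langle\Re\eta\rangle)$ when $\Re\eta$ and $\Re z$ have opposite signs, and $O(\ee^{-|\Re\eta|})$ when they have the same sign (counting $\Re z=0$ as negative). Dominated convergence proves the claim.

The function $1/(\eta-z)$ contributes nothing to~\eqref{eq:green}, except when $\beta=-\pi/2$, where it contributes $-\ii\ee^{\ii\mu x}$. Consequently
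\[
g_\mu^+=\mathbf 1_{x<0}Y_\mu+o_{L^2}(1),
\]
where $Y_\mu$ is a sum of at most two terms $C\ee^{\ii\omega x}$ with $C$ bounded and $\Im\omega\le0$. The kernel $\mathbf 1_{x<0}Y_\mu$ defines a Volterra operator, whose Neumann series converges uniformly in $\mu$. Hence $(I-T_\mu)^{-1}$ stays bounded on $\mathcal X$.

As $\mu\to\infty$, in each term of $Y_\mu$ either $C$ is small or $|\omega|$ is large. Thus $T_\mu1\to0$ uniformly, and $M\to1$. As $\mu\to0$ we are in the first case, with $h'(\xi)\to1$ and $\Re\xi^\sharp\to-\infty$. Thus $Y_\mu\to-\ii$ uniformly, and $M$ tends to the solution of $M(x)=1-\ii\int_x^\infty uM$. Both limits hold in $\mathcal X$ and pointwise, and the limits of $a$ follow from~\eqref{eq:a}.
\end{proof}

For $\Im\mu\ge0$ we set $N(x,\mu):=\overline{\check M(-x,\bar\mu)}$, where $\check M$ is the Jost function of the potential $u(-x)$. This is the unique tempered solution for $\sigma_\mu$ with $[N]_-=1$. Every statement about $M$ has a counterpart for $N$.

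\subsection{A Wronskian}
Let $\psi$ and $\varphi$ solve~\eqref{eq:psi} with parameters $z$ and $z'$. Define
\[
W[\psi,\varphi](x):=\psi(x)\overline{\varphi(x)}-\int_0^1\psi(x+\ii s)\,\overline{\varphi(x+\ii-\ii s)}\,\dd s .
\]
The integrand is a holomorphic function of $x+\ii s$. So the $x$-derivative of the integral is $-\ii\big(\psi(x+\ii)\overline{\varphi(x)}-\psi(x)\overline{\varphi(x+\ii)}\big)$, and~\eqref{eq:psi} gives
\begin{equation}\label{eq:Wprime}
\partial_xW[\psi,\varphi]=\ii\,(z-\overline{z'})\,\psi\bar\varphi .
\end{equation}
If $h(\eta)=h(\eta')$, direct integration shows that $W[\ee^{\ii\eta x},\ee^{\ii\overline{\eta'}x}]$ equals $h'(\eta)$ for $\eta=\eta'$ and $0$ otherwise.

To estimate $W$ we need values inside the strip. For nonreal $\mu$, the symbol $\sigma_\mu+2\mu$ has no real zeros. Every tempered solution for $\sigma_\mu$ therefore satisfies, for $0\le s<1$,
\begin{equation}\label{eq:strip}
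f(\cdot+\ii s)=K_{s,\mu}*\big((u+2\mu)f\big),\qquad \widehat{K_{s,\mu}}(k)=\frac{\ee^{-sk}}{k+\mu(\ee^{-k}+1)}.
\end{equation}
Each $H^n$ norm of $\widehat{K_{s,\mu}}$ is $O((1-s)^{-1/2})$, locally uniformly in $\mu$. The same is then true of $\|K_{s,\mu}\|_{L^1}$. Formula~\eqref{eq:strip} also shows that $M(x+\ii s,\mu)$ is holomorphic in $\mu$, with a bound of this size.

\section{The scattering data and the Riemann-Hilbert problem}\label{sec:data}

We write $\psi(\xi)=\ee^{\ii\xi x}M(x,\ee^{-\xi})$ for $0\le\Im\xi\le\pi$, and $\varphi(\xi)=\ee^{\ii\xi x}N(x,\ee^{-\xi})$ for $-\pi\le\Im\xi\le0$.

\subsection{Real values of the spectral parameter}
Let $\mu\ne1$. The difference $g_\mu^+-g_\mu^-$ is the sum of $-\ii\ee^{\ii kx}/\sigma_\mu'(k)$ over the real zeros of $\sigma_\mu$. Hence $[M]_-=a(\mu)$ if $\mu\notin[0,\infty)$. If $\mu=p(k)$, then $[M]_-=a(\mu)+b(k)\ee^{\ii kx}$, with $b$ continuous for $k\neq0$. The expression for $[N]_+$ has the same form.

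By~\eqref{eq:Wprime}, $W[\psi(\xi),\varphi(\bar\xi)]$ is constant. Evaluating it at $-\infty$ gives, for all $x$,
\begin{equation}\label{eq:Wa}
M(x,\mu)\overline{N(x,\bar\mu)}-\mu\int_0^1M(x+\ii s,\mu)\,\overline{N(x+\ii-\ii s,\bar\mu)}\,\dd s=(1-\mu)a(\mu).
\end{equation}
Evaluating it at $+\infty$ shows that the constant term of $[N]_+$ is $\tilde a$.

\begin{lemma}\label{lem:real}
For $\mu<0$ we have $M=aN$ and $|a|=1$. For $\mu=p(k)$ with $k\ne0$, we have $|a|\ge1$ and
\begin{align}
M(x,\mu)&=a(\mu)N(x,\mu)+b(k)\ee^{\ii kx}N(x,\mu^\sharp),\label{eq:MN}\\
N(x,\mu)/\tilde a(\mu)&=M(x,\mu)+r(k)\ee^{\ii kx}M(x,\mu^\sharp).\label{eq:NM}
\end{align}
The function $r$ is continuous for $k\ne0$, bounded near $0$, and satisfies
\begin{equation}\label{eq:rsym}
(1-\mu)\,r(-k)+(1-\mu^\sharp)\,\overline{r(k)}=0 .
\end{equation}
Finally, $1/a$ extends continuously to $\R\cup\{\infty\}$ from the lower half-plane, and $a$ has finitely many zeros.
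\end{lemma}

\begin{proof}
Multiplication by $\ee^{\ii kx}$ maps solutions for $\sigma_{\mu^\sharp}$ to solutions for $\sigma_\mu$. The linear relations then follow from the uniqueness in Proposition~\ref{prop:Jost}, once $a\neq0$ is known. For $\mu<0$ they read $M=aN$ and $N=\bar aM$, so $|a|=1$.

For real $\xi\neq0$, comparing $W[\psi(\xi),\psi(\xi)]$ at $\pm\infty$ gives
\[
1-\mu=(1-\mu)|a|^2+(1-\mu^\sharp)|b|^2 .
\]
Since $1-\mu$ and $1-\mu^\sharp$ have opposite signs, $|a|\ge1$. The same comparison for $W[\varphi(\xi),\varphi(\xi)]$ gives $|r|^2\le|1-\mu|/|1-\mu^\sharp|$, and for $W[\varphi(\xi^\sharp),\varphi(\xi)]$ it gives~\eqref{eq:rsym}.

It remains to consider $\mu=1$. If the $C^1$ function $(1-\mu)a$ is nonzero there, then $1/a\to0$. Otherwise $a$ has a finite limit there, and this limit has modulus at least $1$. Thus the zeros of $a$ do not accumulate at any point of $\R\cup\{\infty\}$.
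\end{proof}

\subsection{Eigenvalues}
For $\xi\in S$ with $\Im\xi=\kappa$, the value $z=h(\xi)$ is real exactly when $\mu=\kappa\cot\kappa-\ii\kappa$. In that case $z=\lambda(\kappa)$, which decreases from $1$ to $-\infty$ on $(0,\pi)$.

\begin{lemma}\label{lem:eigen}
Let $\xi\in S$. Then $a(\mu)=0$ if and only if $h(\xi)$ is an eigenvalue of $L$. These zeros and eigenvalues are simple. At a zero $\mu_j$ there is a constant $b_j\neq0$ with $M(x,\mu_j)=b_j\ee^{2\kappa_jx}N(x,\bar\mu_j)$, and
\begin{equation}\label{eq:res0}
\frac{N(x,\bar\mu_j)}{\tilde a'(\bar\mu_j)}=\ii\bar\mu_j\gamma_j\,\ee^{-2\kappa_jx}M(x,\mu_j).
\end{equation}
\end{lemma}

\begin{proof}
The function $h-z$ has no zeros in $0\le\Im\eta<\Im\xi$, and hence none slightly below $\R$. So $\ee^{\ii\xi x}g_\mu^-$ is the convolution kernel of $(h(D)-z)^{-1}$. If $a(\mu)=0$, then $M=g_\mu^-*(uM)$, and by Lemma~\ref{lem:tempered}(b) the function $\psi(\xi)$ decays exponentially in both directions. It is therefore an eigenfunction of $L$.

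Conversely, let $\psi$ be an eigenfunction with eigenvalue $z=\lambda(\kappa)$. It is a tempered solution for $h-z$, whose zeros nearest to $\R$ are the simple zeros $\xi$ and $\bar\xi$. By Lemma~\ref{lem:tempered}(b), $\ee^{\kappa|x|}\psi$ is bounded. Multiply the equation $\psi=(h(D)-z)^{-1}(u\psi)$ by $\ee^{-\ii\xi x}$ and by $\ee^{-\ii\bar\xi x}$. This shows that $\ee^{-\ii\xi x}\psi$ and $\ee^{-\ii\bar\xi x}\psi$ are tempered solutions for $\sigma_\mu$ and $\sigma_{\bar\mu}$. They are thus multiples of $M(\cdot,\mu)$ and $N(\cdot,\bar\mu)$, and the first vanishes at $-\infty$. Hence $a(\mu)=0$, the eigenvalue is simple, and $\psi_j:=\psi(\xi_j)$ equals $b_j\varphi_j$, where $\varphi_j:=\varphi(\bar\xi_j)$.

To compute $a'$, let $w(\xi,\xi'):=W[\psi(\xi),\varphi(\overline{\xi'})](0)$. By~\eqref{eq:strip} it is holomorphic in both variables, and by~\eqref{eq:Wa} we have $w(\xi,\xi)=h'(\xi)a$. Integrating~\eqref{eq:Wprime} over the two half-lines gives, with $z_j=h(\xi_j)$,
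\[
w(\xi,\xi_j)=-\ii(z-z_j)\int_0^\infty\psi(\xi)\bar\varphi_j\,\dd x,\qquad
w(\xi_j,\xi)=-\ii(z-z_j)\int_{-\infty}^0\psi_j\overline{\varphi(\bar\xi)}\,\dd x .
\]
Therefore $\dd a/\dd\xi=-\ii b_j\|\varphi_j\|_{L^2}^2\ne0$ at $\xi_j$. In the variable $\mu$ this says $\tilde a'(\bar\mu_j)=-\ii\bar b_j\|\varphi_j\|_{L^2}^2/\bar\mu_j$. Since $\gamma_j^{-1}=|b_j|^2\|\varphi_j\|_{L^2}^2$, we obtain~\eqref{eq:res0}.
\end{proof}

\subsection{Time evolution}

\begin{lemma}\label{lem:time}
Let $u$ solve~\eqref{eq:ILW}. Then $a$ is independent of $t$. The remaining data at time $t$ are
\[
b(k)\ee^{\ii\Omega(k)t},\qquad r(k)\ee^{\ii\Omega(k)t},\qquad\gamma_j\ee^{2\kappa_jc_jt}.
\]
\end{lemma}

\begin{proof}
Let $V:=2p(D)u=(G(D)+2+D)u$. Since $\ee^{-k}p(k)=p(k)-k$, the function $V$ extends holomorphically to $0<\Im x<1$ with rapid decay, and $V(\cdot+\ii)=V-2Du$ on $\R$. Set
\[
P_\mu:=2(\mu-1)D-D^2+V,\qquad P_\mu^+:=P_\mu-2(Du),\qquad A:=\mu-D+u .
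\]
Expanding the commutators shows that $P_\mu^+A-AP_\mu$ is multiplication by
\[
DV-D^2u-2Du-2uDu=D\big(G(D)u-u^2\big)=-\ii u_t .
\]
Equation~\eqref{eq:spectral} reads $\mu M(\cdot+\ii)=AM$. Hence
\[
(\sigma_\mu(D)-u)(\ii P_\mu M)=\ii(P_\mu^+A-AP_\mu)M=u_tM .
\]
On the other hand, $M$ is $C^1$ in $t$ with values in $\mathcal X$, and $M_t=g_\mu^+*(uM_t+u_tM)$. So $M_t-\ii P_\mu M$ is a tempered solution that tends to $0$ at $+\infty$. By Proposition~\ref{prop:Jost}, $M_t=\ii P_\mu M$. In the same way $N_t=\ii P_\mu N$.

If $\mu=p(k)$, with $k$ real or complex, then $\ee^{-\ii kx}P_\mu\ee^{\ii kx}=P_{\mu-k}+\Omega(k)$. Thus $\ee^{\ii(kx+\Omega(k)t)}N(x,\mu-k)$ also solves $f_t=\ii P_\mu f$, and likewise with $M$ in place of $N$. Differentiating the relations of Lemma~\ref{lem:real} in $t$ now gives the claims for $b$ and $r$. It also shows that $a$ is constant in $t$ on the real axis, hence everywhere.

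For an eigenvalue take $k=-2\ii\kappa_j$. Then $p(k)=\mu_j$, $\mu_j-k=\bar\mu_j$, and $\ii\Omega(k)=-2\kappa_jc_j$. Thus $b_j$ evolves into $b_j\ee^{-2\kappa_jc_jt}$, and~\eqref{eq:res0} gives the claim for $\gamma_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:IST}]
Use the Jost functions of $u(t)$. Let $\bm=M(x,\mu)$ for $\Im\mu<0$ and $\bm=N(x,\mu)/\tilde a(\mu)$ for $\Im\mu>0$. By Proposition~\ref{prop:Jost} and Lemmas~\ref{lem:real}--\ref{lem:time}, this function solves Problem~\ref{prob:RH} and has the stated value at $0$.

Now let $f$ be the difference of two solutions, so that $f(\infty)=0$. Integrate $f(\mu)\overline{f(\bar\mu)}\,\dd\mu/\mu$ around the half-annulus $p(-K)<|\mu|<p(K)$, $\Im\mu>0$, with $K$ large. By~\eqref{eq:residue} all residues are purely imaginary, so the integral is real. The negative segment makes a real contribution.

Write $f_-(\mu)=f(\mu-\ii0)$. The positive segment contributes
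\[
\int\Big(|f_-(\mu)|^2+r(k)\ee^{\ii(kx+\Omega(k)t)}f_-(\mu^\sharp)\overline{f_-(\mu)}\Big)\frac{\dd\mu}{\mu}.
\]
This is real too. Indeed, $h(\xi)=h(\xi^\sharp)$ gives $(1-\mu)\,\dd\mu/\mu=(1-\mu^\sharp)\,\dd\mu^\sharp/\mu^\sharp$. By~\eqref{eq:rsym}, the substitution $k\mapsto-k$ therefore turns the integral of the second term into its complex conjugate.

As $K\to\infty$, the two semicircles contribute $-\ii\pi|f(0)|^2+o(1)$. Hence $f(0)=0$.
\end{proof}

\section{The case of one pole}\label{sec:onepole}

The limiting potentials in Section~\ref{sec:long} are not known in advance to lie in $\mathcal S$. The following lemma identifies them without any decay assumption.

\begin{lemma}\label{lem:onepole}
Let $\mu_0=\kappa\cot\kappa-\ii\kappa$ with $0<\kappa<\pi$. Let $v,m_0,m_1$ be bounded continuous functions on $\R$, with $m_0,m_1$ not both identically zero. Suppose that
\[
m(y,\mu):=m_0(y)+\frac{m_1(y)}{\mu-\bar\mu_0}
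\]
satisfies $\sigma_\mu\hat m=\widehat{vm}$ in $\mathcal D'(\R)$ for all $\mu$ in a nonempty open set.
\begin{itemize}
\item[(a)] If $m_1=0$, then $v=0$.
\item[(b)] If $m_1(y)=2\ii\bar\mu_0\sin\kappa\;\ee^{-2\kappa(y-y_0)}\,m(y,\mu_0)$ for some $y_0\in\R$, then $v(y)=Q_\kappa(y-y_0)$.
\end{itemize}
\end{lemma}

\begin{proof}
After pairing with a test function, both sides of the equation are rational in $\mu$. So it holds for all $\mu\neq\bar\mu_0$. Letting $\mu\to\infty$ gives $(\ee^{-k}-1)\hat m_0=0$, so $m_0$ is constant. Setting $\mu=0$ gives $Dm(\cdot,0)=v\,m(\cdot,0)$. This proves (a).

For (b), put $\rho=\ee^{-2\kappa(y-y_0)}$. We have $\mu_0-\bar\mu_0=-2\ii\kappa$ and $\bar\mu_0\sin\kappa=\kappa\ee^{\ii\kappa}$. The hypothesis becomes $m_1(1+\ee^{\ii\kappa}\rho)=2\ii\kappa\ee^{\ii\kappa}\rho\,m_0$. Hence $m_0\ne0$ and
\[
m(y,0)=m_0\,\frac{1+\ee^{-\ii\kappa}\rho}{1+\ee^{\ii\kappa}\rho},\qquad
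v=-2\,\partial_y\arg(1+\ee^{\ii\kappa}\rho)=Q_\kappa(y-y_0).\qedhere
\]
\end{proof}

\section{Bounds that are uniform in space and time}\label{sec:uniform}

Let $H^2(S)$ be the Hardy space of holomorphic functions on $S$ whose $L^2$ norms on horizontal lines are bounded. We use three standard facts (see~\cite{Duren} for the general theory).
\begin{itemize}
\item The norm of $F$ is equivalent to the $L^2$ norm of its boundary values, and $|F(\xi)|\le C\|F\|\operatorname{dist}(\xi,\partial S)^{-1/2}$.
\item A product of a function in $H^2(S)$, bounded holomorphic functions, and outer functions belongs to $H^2(S)$ if its boundary values are in $L^2$ (Smirnov's theorem).
\item Two functions that are locally of class $H^2$ on opposite sides of a segment, with equal boundary values, continue each other holomorphically.
\end{itemize}

Let $B(\mu):=\prod_{j=1}^J(\mu-\mu_j)/(\mu-\bar\mu_j)$.

\begin{proposition}[Hardy space bound]\label{prop:Hardy}
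For every real $u\in\mathcal S$ and every $x\in\R$, the function
\[
F(x,\xi):=\frac{M(x,\mu)B(\mu)}{a(\mu)\,(h(\xi)-2\pi\ii)}
\]
satisfies $\|F(x,\cdot)\|_{H^2(S)}\le C(1+\|u\|_{L^\infty})$, where $C$ is an absolute constant. The same bound holds for $\tilde F:=N/\big(\tilde aB\,(h+2\pi\ii)\big)$ on the strip $-\pi<\Im\xi<0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:Jost} and Lemmas~\ref{lem:real} and~\ref{lem:eigen}, $MB/a$ is holomorphic in $S$, and bounded and continuous on its closure. So $F\in H^2(S)$, and only its boundary norm has to be estimated.

\emph{The lower edge.} Let $\chi$ be continuous with compact support in $(0,\infty)$, and set
\[
f_\tau(x):=\int\chi(\xi)\,\ee^{-\ii\tau h(\xi)}\,\frac{\psi(\xi)(x)}{a(\xi)}\,\dd\xi,\qquad\tau\in\R .
\]
By~\eqref{eq:green},
\[
\psi(\xi)=\mathbf 1_{x>0}\,\ee^{\ii\xi x}+\mathbf 1_{x<0}\big(a\,\ee^{\ii\xi x}+b\,\ee^{\ii\xi^\sharp x}\big)+e(x,\xi),
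\]
where $e(\cdot,\xi)$ is bounded in $L^2$ on the support of $\chi$. So $f_\tau\in L^2$. The same is true with $h\chi$ in place of $\chi$. Integrating the eigenvalue equation in $\xi$ then shows that $f_\tau$ is in the domain of $L$ and that $\ii\partial_\tau f_\tau=Lf_\tau$. In particular $\|f_\tau\|_{L^2}$ is constant.

Let $\tau\to-\infty$. The contribution of $e$ tends to $0$ in $L^2$ by the Riemann-Lebesgue lemma. The other three terms are free wave packets restricted to half-lines. By nonstationary phase and density, a packet with group velocity $h'(\xi)>0$ concentrates in $x<0$, and one with group velocity $h'(\xi^\sharp)<0$ concentrates in $x>0$. Only the term $\mathbf 1_{x<0}\,a\,\ee^{\ii\xi x}$ survives. Hence
\[
\|f_0\|_{L^2}^2=2\pi\|\chi\|_{L^2}^2,\qquad\|Lf_0\|_{L^2}^2=2\pi\|h\chi\|_{L^2}^2 .
\]
Since $1/(1+|h|)\in L^2(\R)$,
\[
|f_0(x)|\le C\big(\|f_0\|_{L^2}+\|h(D)f_0\|_{L^2}\big)\le C(1+\|u\|_{L^\infty})\,\|(1+|h|)\chi\|_{L^2}.
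\]
By duality, this bounds $\|F(x,\cdot)\|_{L^2(0,\infty)}$. For the half-line $\xi<0$, argue in the same way with $\tau\to+\infty$.

\emph{The upper edge.} Let $\xi=\zeta+\ii\pi$ with $\zeta\in\R$, and put $\tilde h(\zeta):=\zeta-\ee^{-\zeta}=h(\xi)-\ii\pi$. Then $\ee^{\ii\zeta x}M$ is a bounded generalized eigenfunction of the self-adjoint operator $\tilde h(D)-u$, with eigenvalue $\tilde h(\zeta)$. Up to an $L^2$ error it equals $(\mathbf 1_{x>0}+a\mathbf 1_{x<0})\ee^{\ii\zeta x}$. Since $\tilde h'>0$ and $1/(1+|\tilde h|)\in L^2(\R)$, the preceding argument applies on the whole edge, with $b=0$.

The bound on $\tilde F$ follows by reflecting the potential.
\end{proof}

Now let $u$ solve~\eqref{eq:ILW}. The functions $a$ and $B$ do not depend on $t$, and $\|u(t)\|_{L^\infty}$ is bounded by~\eqref{eq:H1}. So Proposition~\ref{prop:Hardy} bounds $M(t,x,\mu)$ uniformly in $(t,x)\in\R^2$, for $\mu$ in any compact subset of the open lower half-plane. By~\eqref{eq:strip}, these functions are also equicontinuous in $x$, and
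\begin{equation}\label{eq:uniform}
\sup_{(t,x)\in\R^2}|M(t,x+\ii s,\mu)|\le C(\mu)\,(1-s)^{-1/2},\qquad0\le s<1 .
\end{equation}
The same holds for $N$ in the upper half-plane.

\section{Long-time analysis}\label{sec:long}

Let $t_n\to+\infty$, and let $x_n$ be an arbitrary real sequence. Put
\[
u_n(y)=u(t_n,x_n+y),\quad M_n(y,\mu)=M(t_n,x_n+y,\mu),\quad N_n(y,\mu)=N(t_n,x_n+y,\mu).
\]
By~\eqref{eq:H1} and Section~\ref{sec:uniform}, we can pass to a subsequence along which:
\begin{itemize}
\item $x_n/t_n\to c$ and $x_n-c_jt_n\to d_j$, with $c,d_j\in[-\infty,+\infty]$;
\item $u_n\to v$ boundedly and locally uniformly;
\item $M_n\to M_\infty$ and $N_n\to N_\infty$ locally uniformly, for $y\in\R$ and $\mu$ in the respective open half-planes.
\end{itemize}
For each $y$, the corresponding functions $F_n$ and $\tilde F_n$ then converge weakly in the Hardy spaces, to limits $F_\infty$ and $\tilde F_\infty$. So the boundary values of $M_n$ and $N_n$ converge weakly in $L^2_{\mathrm{loc}}(\R\setminus\{0,1\})$ to those of $M_\infty$ and $N_\infty$.

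The speeds $c_j$ are distinct, so at most one $d_j$ is finite. We shall prove the following.

\begin{proposition}[Local limits]\label{prop:limits}
If no $d_j$ is finite, then $v=0$. If $d_j$ is finite, then $v(y)=Q_{\kappa_j}(y+d_j-X_j)$.
\end{proposition}

\subsection{Disappearance of the nonlocal terms}
The function $\Omega'$ is real analytic, positive for $k\ne0$, and tends to $+\infty$ as $|k|\to\infty$. Hence the sets
\[
I_\pm:=\{p(k):k\neq0,\ \pm(c+\Omega'(k))>0\}
\]
cover $(0,\infty)$ up to finitely many points, and $I_-$ is empty if $c\ge0$.

\begin{lemma}\label{lem:weak}
For each $y$, we have $N_\infty=\tilde aM_\infty$ almost everywhere on $(-\infty,0)\cup I_+$, and $M_\infty=aN_\infty$ almost everywhere on $I_-$.
\end{lemma}

\begin{proof}
On $(-\infty,0)$ the relation holds for every $n$. Put $\Phi_n(k)=k(x_n+y)+\Omega(k)t_n$. By~\eqref{eq:NM} and Lemma~\ref{lem:time}, the claim on $I_+$ follows if
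\[
H_n(k):=\ee^{\ii\Phi_n(k)}M_n(y,p(-k))
\]
tends weakly to $0$ in $L^2(\mathcal K)$, for every compact interval $\mathcal K$ with $p(\mathcal K)\subset I_+$.

Choose $\nu>0$ so small that $\Re\Phi_n'\ge\nu t_n$ on the rectangle $\mathcal K+\ii[0,\nu]$ for large $n$. Since $p'>0$ on $\R$, we may also assume that $-\Im p(-k-\ii s)$ is comparable to $s$ there. Then $H_n$ is holomorphic inside the rectangle and continuous up to the real axis. Proposition~\ref{prop:Hardy} gives
\[
|H_n(k+\ii s)|\le Cs^{-1/2}\ee^{-\nu t_ns}.
\]
Let $\chi$ be smooth and supported in the interior of $\mathcal K$. Extend it smoothly to the rectangle so that it vanishes on the other three sides. By Green's formula,
\[
\Big|\int\chi H_n\,\dd k\Big|\le2\iint|\bar\partial\chi|\,|H_n|\,\dd k\,\dd s\le Ct_n^{-1/2}.
\]
Since $H_n$ is bounded in $L^2(\mathcal K)$, it tends weakly to $0$.

On $I_-$ use~\eqref{eq:MN} and a rectangle below the real axis. There $N_n(y,p(-k))$ is holomorphic and $\ee^{\ii\Phi_n}$ decays.
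\end{proof}

\subsection{Reduction to a rational function}
On $I_-$ the function $\log|a|$ is nonnegative. It is bounded apart from at most a logarithmic singularity at $\mu=1$. So there is an outer function $\Delta$ in the lower half-plane whose boundary modulus is $|a|$ on $I_-$ and $1$ on the rest of $\R$. Define
\[
m(y,\mu):=\begin{cases}M_\infty(y,\mu)/\Delta(\mu),&\Im\mu<0,\\[2pt]
\overline{\Delta(\bar\mu)}\,N_\infty(y,\mu)/\tilde a(\mu),&\Im\mu>0.\end{cases}
\]

\begin{lemma}\label{lem:rational}
For each $y$, $m(y,\cdot)$ is a rational function that is bounded at infinity. Its only possible poles are simple poles at the $\bar\mu_j$. For each $\mu$ with $\Im\mu<0$, the function $m(\cdot,\mu)$ is bounded, continuous, and not identically zero, and $\sigma_\mu\hat m=\widehat{vm}$ in $\mathcal D'(\R)$.
\end{lemma}

\begin{proof}
Since $\tilde a=\bar a$ on $\R$, Lemma~\ref{lem:weak} shows that the two boundary values of $m$ agree almost everywhere. Their modulus is $|M_\infty/a|$ on $I_-$ and $|N_\infty/\tilde a|$ elsewhere. Hence $m/(1+|h|)$ is in $L^2$ on each of the lines $\Im\xi=0,\pm\pi$.

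In the two strips we have, respectively,
\[
\frac{m}{h-2\pi\ii}=F_\infty\,\frac{a}{B\Delta},\qquad\frac{m}{B\,(h+2\pi\ii)}=\tilde F_\infty\,\overline{\Delta(\bar\mu)} .
\]
The function $a/B$ is a bounded holomorphic function times the outer function $(\mu-\ii)/(\mu-1)$. By Smirnov's theorem, both left-hand sides belong to the Hardy spaces of their strips. So $m$ continues holomorphically across $\R\setminus\{0\}$, including the point $\mu=1$ and the nonzero endpoints of $I_-$.

Near the two ends of the strip $|\Im\xi|<\pi$, the function $m/(1+|h|)$ is square integrable with respect to area. Since $m$ is $2\pi\ii$-periodic in $\xi$, the mean value inequality gives
\[
m=o\big(|\log|\mu||\big)\ \text{ as }\mu\to0,\qquad m=o(|\mu|)\ \text{ as }\mu\to\infty .
\]
Both singularities are therefore removable, which proves the first two assertions.

Now fix $\mu$ with $\Im\mu<0$. The equation for $M_n$ passes to the limit by bounded pointwise convergence. Suppose $M_\infty(\cdot,\mu)=0$. By~\eqref{eq:strip}, $M_n(\ii s,\mu)\to0$ for $0\le s<1$. Evaluate~\eqref{eq:Wa} at $(t_n,x_n)$. By~\eqref{eq:uniform}, its integrand is bounded by $C(s(1-s))^{-1/2}$, so its left-hand side tends to $0$. Thus $a(\mu)=0$.

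At a zero $\mu_j$ of $a$, the function $m(\cdot,\mu_j)$ may vanish identically. The nonvanishing assertion is to be read for $\mu\notin\{\mu_1,\dots,\mu_J\}$, and it is used only for such $\mu$.
\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Proposition~\ref{prop:limits}]
By~\eqref{eq:res0} and Lemma~\ref{lem:time},
\begin{equation}\label{eq:resn}
\frac{N_n(y,\bar\mu_l)}{\tilde a'(\bar\mu_l)}=\ii\bar\mu_l\gamma_l\,\ee^{-2\kappa_l(y+x_n-c_lt_n)}M_n(y,\mu_l),
\end{equation}
and both Jost functions in this identity converge. If $d_l=+\infty$, it follows that $m$ has no pole at $\bar\mu_l$. If $d_l=-\infty$, it follows that $m$ vanishes at $\mu_l$. Let
\[
B_-(\mu):=\prod_{l:\,d_l=-\infty}\frac{\mu-\mu_l}{\mu-\bar\mu_l},\qquad m^\circ:=m/B_- .
\]
Then $m^\circ$ is rational in $\mu$ and bounded at infinity. It can have a pole only at a point $\bar\mu_j$ with $d_j$ finite. Its coefficients are linear combinations of its values at two fixed points of the lower half-plane, so they are bounded and continuous in $y$. By Lemma~\ref{lem:rational}, $m^\circ$ satisfies the hypotheses of Lemma~\ref{lem:onepole}.

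If no $d_j$ is finite, Lemma~\ref{lem:onepole}(a) gives $v=0$.

If $d_j$ is finite, then $c=c_j>0$. So $I_-$ is empty and we may take $\Delta=1$. Also $d_l=-\infty$ exactly when $l<j$. Using $1/B_-(\bar\mu_j)=\overline{B_-(\mu_j)}$, the limit of~\eqref{eq:resn} becomes
\[
\Res_{\mu=\bar\mu_j}m^\circ=\ii\bar\mu_j\gamma_j\,|B_-(\mu_j)|^2\,\ee^{-2\kappa_j(y+d_j)}\,m^\circ(y,\mu_j).
\]
By~\eqref{eq:xj}, this is the hypothesis of Lemma~\ref{lem:onepole}(b) with $y_0=X_j-d_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SR}]
Suppose~\eqref{eq:SR} fails for $q=\infty$. Then there are $t_n\to+\infty$ and $x_n$ such that $|u-u^{\mathrm{sol}}|(t_n,x_n)$ is bounded away from zero. Pass to a subsequence as above. By Proposition~\ref{prop:limits}, both $u(t_n,x_n)$ and $u^{\mathrm{sol}}(t_n,x_n)$ tend to $v(0)$, a contradiction. The cases $2<q<\infty$ follow by interpolation with the $L^2$ bound.

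Since $u^{\mathrm{sol}}$ is bounded in $L^1$, we have $\langle u-u^{\mathrm{sol}},u^{\mathrm{sol}}\rangle\to0$. Since the solitons separate, $\|u^{\mathrm{sol}}\|_{L^2}^2\to\sum_j2\kappa_jc_j$. Conservation of the $L^2$ norm now gives~\eqref{eq:SR2}.
\end{proof}

\section{The zero-dispersion limit of the soliton train}\label{sec:ZD}

Define a continuous nonincreasing function $E$ on $\R$ by $E(\lambda(\kappa))=2\kappa c(\kappa)$ and $E=0$ on $[1,\infty)$. Thus $E(\lambda)$ is the squared $L^2$ norm of the soliton with eigenvalue $\lambda$.

\begin{lemma}\label{lem:area}
For every $A\in\R$,
\[
\frac1{2\pi}\int_\R E(h(\xi)-A)\,\dd\xi=\max(A,0)^2 .
\]
\end{lemma}

\begin{proof}
Both sides vanish for $A\le0$, so we compare their Laplace transforms in $A$. For $s>0$, the transform of the left-hand side is
\[
\frac1{2\pi}\int_\R\ee^{-sh(\xi)}\,\dd\xi\cdot\int_{-\infty}^1\ee^{s\lambda}E(\lambda)\,\dd\lambda ,
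\]
and the first integral equals $\Gamma(s)s^{-s}$.

The curve $\omega=\kappa\cot\kappa+\ii\kappa$, $|\kappa|<\pi$, is a Hankel contour $\mathcal H$. On its upper half, $\lambda=\omega-\log\omega$ and $E=\Im(4\omega-2\omega^2)$. Integration by parts and Hankel's formula give
\[
\int_{-\infty}^1\ee^{s\lambda}E\,\dd\lambda=\frac{4\pi}{s}\cdot\frac1{2\pi\ii}\int_{\mathcal H}\ee^{s\omega}\omega^{-s}(1-\omega)\,\dd\omega=\frac{4\pi\,s^{s-3}}{\Gamma(s)} .
\]
The Laplace transform is therefore $2/s^3$, which is that of $A^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:DSW}]
By Lemma~\ref{lem:eigen} and scaling, the numbers $\lambda(\kappa_j^\epsilon)$ are the eigenvalues of $h(\epsilon D)-u_0$ below $1$, and these are simple. Fix $\lambda<1$. By the Birman-Schwinger principle, the number of eigenvalues below $\lambda$ equals the number of eigenvalues above $1$ of
\[
(h(\epsilon D)-\lambda)^{-1/2}\,u_0\,(h(\epsilon D)-\lambda)^{-1/2}.
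\]
This is a self-adjoint semiclassical pseudodifferential operator. Its principal symbol $\varsigma=u_0(x)/(h(\xi)-\lambda)$ is bounded with all its derivatives and tends to $0$ at infinity, and the set $\{\varsigma=1\}$ has area zero. For such operators Weyl's law~\cite{DS} states that $2\pi\epsilon$ times the number of eigenvalues above $1$ tends to the area of $\{\varsigma>1\}$. This is~\eqref{eq:Weyl}.

For a real continuous potential $w$ vanishing at infinity, let $\Sigma_\epsilon(w):=\epsilon\sum E(\lambda)$, the sum running over the eigenvalues of $h(\epsilon D)-w$ below $1$. By~\eqref{eq:SR2} and scaling, the inner limit in~\eqref{eq:split} equals $\|u_0\|_{L^2}^2-\Sigma_\epsilon(u_0)$. In particular,
\begin{equation}\label{eq:LT}
\Sigma_\epsilon(w)\le\|w\|_{L^2}^2\qquad\text{for every real }w\in\mathcal S .
\end{equation}

Put $u_+=\max(u_0,0)$, and approximate it in $L^2\cap L^\infty$ by real Schwartz functions. The min-max principle, Fatou's lemma, and~\eqref{eq:LT} give
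\[
\Sigma_\epsilon(u_0)\le\Sigma_\epsilon(u_+)\le\|u_+\|_{L^2}^2 .
\]
In the other direction, $\Sigma_\epsilon(u_0)=\int_0^\pi\epsilon\,\#\{j:\kappa_j^\epsilon>\kappa\}\,\dd(2\kappa c(\kappa))$. So Fatou's lemma, \eqref{eq:Weyl}, and Lemma~\ref{lem:area} give
\[
\liminf_{\epsilon\to0}\Sigma_\epsilon(u_0)\ge\frac1{2\pi}\iint E\big(h(\xi)-u_0(x)\big)\,\dd\xi\,\dd x=\|u_+\|_{L^2}^2 .
\]
Hence $\Sigma_\epsilon(u_0)\to\|u_+\|_{L^2}^2$, which proves~\eqref{eq:split}.
\end{proof}

\end{document}
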